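\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}

\title[Fano hypersurfaces with three random coefficients]{The Hasse principle for Fano hypersurfaces\\ with three random coefficients}
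\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Browning, Le Boudec and Sawin, completed by Browning and Zanoli, a Fano hypersurface over $\Q$ almost always satisfies the Hasse principle when all of its coefficients are chosen at random. We prove that three random coefficients suffice. Take any smooth hypersurface of degree $d$ in $\mathbb{P}^n$, with $n \geq d \geq 3$, and vary the coefficients of three explicit monomials. Then $100\%$ of the resulting hypersurfaces satisfy the Hasse principle. The same holds in every linear system that has a smooth member and contains $8d-8$ explicit monomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n \geq d \geq 3$ and let $F \in \Z[x_0, \dots, x_n]$ be a non-singular form of degree $d$, so that $F=0$ is a smooth Fano hypersurface. We put $k = \lfloor d/3 \rfloor$ and introduce the monomials
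\[
M_1 = x_0^{d-k} x_1 \cdots x_k, \qquad M_2 = x_0^{d-k} x_{k+1} \cdots x_{2k}, \qquad M_3 = x_0^{2k+1} x_{2k+1} \cdots x_{d-1}.
\]
For $d=3$ these are $x_0^2x_1$, $x_0^2x_2$ and $x_0^3$. Let $V_{\ba} \subset \mathbb{P}^n$ be the hypersurface
\[
F + a_1M_1 + a_2M_2 + a_3M_3 = 0.
\]
Writing $|\cdot|$ for the Euclidean norm, we shall study the proportion
\[
\varrho_F(A) = \frac{\#\{\ba \in \Z^3 : |\ba| \leq A, \ V_{\ba}(\Q) \neq \emptyset\}}{\#\{\ba \in \Z^3 : |\ba| \leq A\}}.
\]
Let $\varrho_F^{\mathrm{loc}}(A)$ be the corresponding proportion of everywhere locally soluble hypersurfaces, and let $\sigma_p$ be the Haar measure of the set of $\ba \in \Z_p^3$ with $V_{\ba}(\Q_p) \neq \emptyset$.

Poonen and Voloch \cite[Conjecture~2.2(ii)]{PV} predicted that the Hasse principle holds for $100\%$ of Fano hypersurfaces of given degree and dimension. Browning, Le Boudec and Sawin \cite[Theorem~1.1]{BLS} proved this for $(d,n) \neq (3,3)$, and Browning and Zanoli \cite[Theorem~1.1]{BZ} have recently settled the case of cubic surfaces. In both works the average runs over all $\binom{n+d}{d}$ coefficients.

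Less is known in smaller families. Yeon \cite{Yeon} and Flores and Yeon \cite{FY} consider coefficient vectors subject to one non-singular equation, and Browning and Sawin \cite{BS} consider coefficients $\pm 1$ in large degree. Br\"udern and Dietmann \cite[Theorem~1.3]{BD} treat diagonal hypersurfaces, which depend on $n+1$ parameters, when $n>3d$. Without any averaging one has the theorem of Birch \cite{Birch}, which needs $n \geq (d-1)2^d$; see \cite{DW} for a recent improvement.

Our main result reduces the number of random coefficients to three. It covers the whole Fano range and asks nothing of $F$ beyond non-singularity.

\begin{theorem}\label{T1}
Let $n \geq d \geq 3$ and let $F \in \Z[x_0,\dots,x_n]$ be any non-singular form of degree $d$. Then
\[
\lim_{A \to \infty} \varrho_F(A) = \lim_{A \to \infty} \varrho_F^{\mathrm{loc}}(A) = \prod_p \sigma_p > 0.
\]
Moreover, let $m = \lfloor (2d+1)/3 \rfloor$ and $\varepsilon>0$. The first limit is unchanged if the rational point is required to have a representative $\bx \in \Z^{n+1}$ with $|\bx| \leq A^{1/m+\varepsilon}$.
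\end{theorem}

For example, one may freeze $17$ of the $20$ coefficients of any smooth cubic surface, or $67$ of the $70$ coefficients of any smooth quartic threefold, and the Hasse principle still holds with probability $1$. We leave out quadrics because of the Hasse--Minkowski theorem.

We do not prove that the convergence in Theorem~\ref{T1} is uniform in $F$, so the results of \cite{BLS,BZ} are not formal consequences of it. They are contained in our second theorem. Let $\mathscr{M}_1$ be the set of the $6d-2$ monomials of degree $d$ in $x_0, \dots, x_3$ whose degree in $(x_2,x_3)$ is at most $2$, and let
\[
\mathscr{M} = \mathscr{M}_1 \cup \bigl\{ x_0^{d+2-j} x_1^{j-4} x_i x_j : i \in \{0,2\}, \ 4 \leq j \leq d \bigr\}.
\]
Thus $\#\mathscr{M} = 8d-8$. As in \cite{BLS}, the height of a hypersurface is the Euclidean norm of its primitive coefficient vector.

\begin{theorem}\label{T2}
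Let $n \geq d \geq 3$. Let $\mathscr{L}$ be a $\Q$-vector space of forms of degree $d$ in $x_0, \dots, x_n$ that contains $\mathscr{M}$ and at least one non-singular form. When ordered by height, $100\%$ of the hypersurfaces defined by elements of $\mathscr{L}$ satisfy the Hasse principle.
\end{theorem}

The space of all forms gives the Poonen--Voloch conjecture for Fano hypersurfaces of degree at least $3$. The span of $\mathscr{M}$ and a single form gives the following.

\begin{corollary}
Every smooth Fano hypersurface of degree $d \geq 3$ over $\Q$ lies in a linear system of positive dimension at most $8d-8$ in which $100\%$ of the members satisfy the Hasse principle.
\end{corollary}

We have not been able to reduce the number of coefficients in Theorem~\ref{T1} to two or one, and we do not claim that three is the least possible. Three is the point at which our method stops, since it is the smallest number for which two given points typically lie on a positive-dimensional subfamily. We also obtain no rate of convergence.

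As in \cite{BD,BLS}, the proofs rest on a second moment, which is studied with the geometry of numbers. The new feature is that we look for points whose coordinate $x_0$ is very small. The lattices that arise are then only slightly too sparse to be counted one at a time, and the deficit is recovered by applying Weyl's inequality in the variable $x_d$. Our weights and our treatment of small primes are a version of Green's $W$-trick \cite{Green}, in the form used by Browning and Prendiville \cite{BPr}. For Theorem~\ref{T2} we borrow from Browning and Zanoli \cite[\S 2]{BZ}, who build on Zanoli \cite{Zanoli}, the idea of discarding badly shaped points and multiplying short linear forms together.

\section{Roadmap of the proof}

Both theorems concern a family
\[
f_{\ba} = F + a_1M_1 + \dots + a_rM_r, \qquad \ba \in \Z^r.
\]
In Theorem~\ref{T1} we have $r=3$. In Theorem~\ref{T2} we take $F=0$ and let $M_1, \dots, M_r$ be a basis, containing $\mathscr{M}$, of the lattice of integral forms in $\mathscr{L}$. In both cases the discriminant of $f_{\ba}$ is a non-zero polynomial in $\ba$.

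Let $\Omega_p$ be the set of $\alpha \in \Z_p^r$ such that $f_\alpha$ is non-singular and has a non-trivial zero over $\Q_p$. In the setting of Theorem~\ref{T2} we define $\Omega_\infty \subset \R^r$ in the same way, while in that of Theorem~\ref{T1} we put $\Omega_\infty = (\R^\times)^3$. These sets are open and their boundaries have measure zero. For $w \geq 2$ let
\[
\Omega(w) = \Omega_\infty \times \prod_{p \leq w} \Omega_p.
\]
A \emph{cell} centred at $\alpha \in \Omega(w)$ is a set $\mathcal{U} = U \times \prod_{p \leq w} (\alpha_p + p^N\Z_p^r)$, where $U$ is an open ball centred at $\alpha_\infty$. We call it small if $U$ is small and $N$ is large. We write $\mathcal{U}(A)$ for the set of $\ba \in \Z^r$ with $(\ba/A, \ba, \dots, \ba) \in \mathcal{U}$.

\begin{proposition}\label{P1}
In the setting of Theorem~\ref{T1}, let $w$ be large in terms of $F$ and let $\alpha \in \Omega(w)$. Let $\mathcal{U}$ be a sufficiently small cell centred at $\alpha$. As $A \to \infty$, the proportion of $\ba \in \mathcal{U}(A)$ for which $f_{\ba}$ has no integral zero with $0<|\bx| \leq A^{1/m+\varepsilon}$ is at most $O_d(w^{-1/2d}) + o(1)$.
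\end{proposition}

\begin{proposition}\label{P2}
In the setting of Theorem~\ref{T2}, let $\alpha \in \Omega(w)$ and let $\mathcal{U}$ be a sufficiently small cell centred at $\alpha$. As $A \to \infty$, the proportion of $\ba \in \mathcal{U}(A)$ for which $f_{\ba}$ has no non-trivial integral zero is at most $O_d(1/w) + o(1)$.
\end{proposition}

These results will be proved in Sections~\ref{S4} and~\ref{S5}. We first deduce the theorems.

\begin{proof}[Proof of Theorems~\ref{T1} and \ref{T2}]
In the second setting we give $\R^r$ the norm induced by the coefficients of $f_{\ba}$. Let $\pi_w$ be the product of the measures of the $\Omega_p$ for $p \leq w$ and of the proportion of the unit ball that lies in $\Omega_\infty$. The everywhere locally soluble $\ba$ have upper density at most $\pi_w$.

By the Vitali covering theorem, the part of $\Omega(w)$ above the open unit ball can be filled, up to a set of arbitrarily small measure, by finitely many disjoint cells to which the relevant proposition applies. So the soluble $\ba$ have lower density at least $(1-O_d(w^{-1/2d}))\pi_w$. In the first setting this includes the bound for $|\bx|$. Letting $w \to \infty$, we find that both densities exist and equal $\lim \pi_w$. Primitive vectors have positive density, so Theorem~\ref{T2} follows.

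For Theorem~\ref{T1} it remains to prove positivity. By the lower bound above, it suffices to show that each $\sigma_p$ is positive. If $F$ has no term $x_d^d$, then all the $V_{\ba}$ contain a common coordinate point. Otherwise choose $\bx \in \Z^{n+1}$ with $x_0 = \dots = x_{d-1} = 1$ and $\partial_dF(\bx) \neq 0$. This is a smooth point of $V_{\ba}$ for $\ba = (-F(\bx),0,0)$, so all $p$-adically nearby members have a $\Q_p$-point.
\end{proof}

We now fix notation for the proofs of the propositions. Put $W = \prod_{p \leq w} p^N$, choose $\ba_0 \in \Z^r$ congruent to $\alpha_p$ modulo $p^N$ for all $p \leq w$, and write
\[
\ba = \ba_0 + W\bb.
\]
Let $\omega \geq 0$ be a smooth function of integral $1$, with compact support in $W^{-1}U$, and set
\[
\langle Z \rangle = \frac{1}{A^r} \sum_{\bb \in \Z^r} \omega(\bb/A) Z(\bb).
\]
Since $\omega$ can approximate a normalised indicator function, it suffices to prove the propositions with proportions measured by $\langle \cdot \rangle$. Implied constants marked with a subscript $d$ depend only on $d$. All others may depend on every quantity that is fixed as $A \to \infty$.

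\section{Tools from the geometry of numbers}

\subsection{Lattice point counting estimates}

We write $e(z) = \exp(2\pi i z)$, and $\|z\|$ for the distance from $z$ to $\Z$.

\begin{lemma}\label{LPoisson}
Let $\omega$ be smooth and compactly supported on $\R^r$, and let $\delta>0$. Let $\mathsf{U} : \Z^r \to \Z^s$ be a linear map of rank $s$ whose kernel contains $r-s$ independent vectors of norm at most $A^{1-\delta}$. Let $\Gamma \subset (\R/\Z)^s$ be the annihilator of its image, and let $\varphi$ be the density of the image under $\mathsf{U}$ of the measure $A^{-r}\omega(\bb/A)\,\mathrm{d}\bb$. Then for any $j \geq 1$ we have
\[
\frac{1}{A^r} \sum_{\mathsf{U}\bb = \bt} \omega(\bb/A) = \varphi(\bt) \sum_{\gamma \in \Gamma} e(\gamma \cdot \bt) + O(A^{-j}),
\]
uniformly in $\mathsf{U}$ and $\bt \in \Z^s$.
\end{lemma}

\begin{proof}
Both sums vanish unless $\bt$ is in the image of $\mathsf{U}$. In that case $\bb$ runs over a coset of the kernel, which is a lattice of determinant $\det(\mathsf{U}\mathsf{U}^T)^{1/2}/\#\Gamma \geq 1$. Apply Poisson summation on this coset. The zero frequency gives the main term. Every other vector of the dual lattice has a non-zero integral inner product with one of the given vectors, so it has norm at least $A^{\delta-1}$. Rapid decay of the Fourier transform finishes the proof.
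\end{proof}

If $\gamma \in (\R/\Z)^2$ has order $q$, then $\Lambda_\gamma = \{\bc \in \Z^2 : \gamma \cdot \bc = 0\}$ has index $q$ in $\Z^2$.

\begin{lemma}\label{Lplane}
Let $q \geq 1$ and let $\bc, \bc' \in \Z^2$ be non-zero.
\begin{enumerate}
\item[(i)] If a symmetric convex set of area $S$ contains two independent vectors of a lattice of determinant $q$, then it contains $O(S/q)$ points of that lattice.
\item[(ii)] There are at most $q\gcd(q,\bc)$ elements $\gamma$ of order $q$ with a given value of $\gamma \cdot \bc$.
\item[(iii)] There are at most $\gcd(\bc')\gcd(q,\det(\bc,\bc'))$ elements $\gamma$ of order $q$ with given values of $\gamma \cdot \bc$ and $\gamma \cdot \bc'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) both successive minima are at most $1$, so the claim follows from Minkowski's second theorem. In (ii) and (iii) the elements lie in a coset of the kernel of a linear map on $(\Z/q\Z)^2$. The Smith normal form gives the stated bounds for this kernel.
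\end{proof}

We shall combine Lemma~\ref{Lplane} with the elementary estimates
\begin{equation}\label{gcdsum}
\sum_{q \leq Y} \frac{\gcd(q,\Delta)}{q} \ll \tau(\Delta)\log 2Y, \qquad \sum_{q>Y} \frac{\gcd(q,\Delta)}{q^2} \ll \frac{\tau(\Delta)}{Y},
\end{equation}
where $\Delta \neq 0$ and $\tau$ is the divisor function.

\subsection{Classical facts about polynomials}

Let $P \in \Z[h]$ have degree $d$ and leading coefficient coprime to $q$. Hua's bound \cite[Theorem~7.1]{Vaughan} implies that
\begin{equation}\label{Hua}
\frac1q \sum_{h \bmod q} e(P(h)/q) \ll_d q^{-1/2d}.
\end{equation}
Bombieri and Pila \cite[Theorem~5]{BP} show that an absolutely irreducible plane curve of degree $j \geq 2$ has $O_{j,\delta}(B^{1/j+\delta})$ integral points in any square of side $B \geq 1$, for any $\delta>0$. We also need the following form of Weyl's inequality.

\begin{lemma}\label{LWeyl}
Let $\psi \in \R[j]$ have degree at most $d$, and let $\beta$ be its coefficient of $j^d$. Suppose that $\|s\beta\| > K^{1/10-d}$ for all integers $1 \leq s \leq K^{1/10}$. Then there is $c_d>0$ such that $\sum_{j \leq K} e(\psi(j)) \ll_d K^{1-c_d}$.
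\end{lemma}

\begin{proof}
By Dirichlet's theorem there is a reduced fraction $b/s$ with $s \leq K^{d-1/10}$ and $|s\beta-b| \leq K^{1/10-d}$. By assumption $s>K^{1/10}$. Now apply \cite[Lemma~2.4]{Vaughan}.
\end{proof}

\section{With three coefficients the counting function is rarely zero}\label{S4}

This section is devoted to Proposition~\ref{P1}. We build a counting function in Sections~\ref{S41} and~\ref{S42}, estimate its first moment in Section~\ref{S43}, and spend the remaining sections on its second moment.

Let $\lambda$ be the coefficient of $x_d^d$ in $F$. If $\lambda=0$ there is nothing to prove, so we assume that $0<|\lambda| \leq w$. Write $M_i = x_0^{d-k_i}y_i$, where
\[
k_1=k_2=k, \qquad k_3 = d-1-2k \in \{k-1,k,k+1\}.
\]
The $y_i$ are products of disjoint sets of variables, $y_1y_2y_3 = x_1 \cdots x_{d-1}$, and $m = d-\max k_i$. We speak of the \emph{narrow case} if $k_3=k+1$, that is if $d \equiv 2 \bmod 3$. Otherwise we are in the \emph{wide case}.

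\subsection{The local data}\label{S41}

For $\xi \in \R^d$ and $\beta \in \R^3$ we put
\[
F_\infty(\xi) = F(0,\xi_1,\dots,\xi_d,0,\dots,0), \qquad Y_\beta = \sum_{i:\,k_i=d-m} \beta_iy_i, \qquad R = \frac{F_\infty}{y_3}.
\]

\begin{lemma}\label{Lreal}
There is a compact box $\mathcal{B} \times I \subset (\R^\times)^{d-1} \times \R$, with non-empty interior, having the following properties.
\begin{enumerate}
\item[(i)] The derivative $\partial_dF_\infty$ does not vanish on $\mathcal{B} \times I$.
\item[(ii)] In the narrow case, $\xi \mapsto (\xi_1,\dots,\xi_{d-2},R,\partial_dR)$ is bi-Lipschitz on $\mathcal{B} \times I$.
\item[(iii)] For all $\beta$ near $\alpha_\infty$ and all $(\xi_1,\dots,\xi_{d-1}) \in \mathcal{B}$, the function $F_\infty+Y_\beta$ has opposite signs at the two ends of the middle third of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The non-zero multilinear form $Y_{\alpha_\infty}$ takes both signs. So we can choose non-zero $\xi_1,\dots,\xi_{d-1}$ with $\lambda Y_{\alpha_\infty}(\xi)<0$. In the narrow case $\xi_{d-1}$ divides $y_3$, and the Jacobian of $(R,\partial_dR)$ with respect to $(\xi_{d-1},\xi_d)$ is a polynomial in $\xi_d$ with leading term $d\lambda^2\xi_d^{2d-2}/(y_3^2\xi_{d-1})$. For large positive $\xi_d$, this Jacobian and $\partial_dF_\infty$ are therefore non-zero, and $\lambda F_\infty>0$.

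Multiply $\xi$ by $(-Y_{\alpha_\infty}(\xi)/F_\infty(\xi))^{1/m}$. By homogeneity we get a zero of $F_\infty+Y_{\alpha_\infty}$ with the same non-vanishing properties. Take a small box about this point, and then shrink $\mathcal{B}$ to ensure (iii).
\end{proof}

We assume that $U$ is small enough for (iii) to hold for all $\beta \in U$.

For $p \leq w$, the $\Q_p$-points of the smooth hypersurface $f_{\alpha_p}=0$ are Zariski dense. So there is a zero $\zeta_p$ at which $x_0 \cdots x_n\,\partial_dF$ does not vanish. After scaling, we may assume that $\zeta_p \in \Z_p^{n+1}$ and $\zeta_{p,0}=t$ for all $p \leq w$, where $t$ is a positive integer composed of primes $p \leq w$. Put
\[
g = \prod_{p \leq w} p^{\min_i v_p(M_i(\zeta_p))}, \qquad g' = \prod_{p \leq w} p^{v_p(\partial_dF(\zeta_p))},
\]
and consider the conditions
\begin{equation}\label{cong}
x_j \in \zeta_{p,j} + gW\Z_p \quad (j \neq d), \qquad x_d \in \zeta_{p,d} + \frac{gW}{g'}\Z_p \qquad (p \leq w).
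\end{equation}
For large $N$ they fix the $p$-adic valuations of the $x_j$ and of $\partial_dF(\bx)$. They also imply that $gW \mid f_{\ba_0}(\bx)$, by Taylor expansion of $f_{\alpha_p}$ at $\zeta_p$ and because $g \mid M_i(\bx)$.

Next we note that $F(0,x_1,\dots,x_n)$ is squarefree. Indeed, if $H$ were a repeated factor, then a point with $x_0=H=\partial_0F=0$ would be singular, and such a point exists since $n \geq 3$. As $\lambda \neq 0$, the discriminant of this form with respect to $x_d$ is non-zero. Hence we can fix integers $x_{d+1},\dots,x_n$ satisfying \eqref{cong} such that
\[
\Phi(x_1,\dots,x_d) = F(0,x_1,\dots,x_n)
\]
has non-zero discriminant with respect to $x_d$.

Let $\mathbb{K}$ be a number field containing the $gW$-th roots of unity, over which an absolutely irreducible factor of $\Phi$ is defined. Let $\ell$ be a large prime that splits completely in $\mathbb{K}$. Then $\ell \equiv 1 \bmod gW$, and by the Lang--Weil estimate \cite{LW} this factor has $(1+o(1))\ell^{d-1}$ zeros modulo $\ell$. Call $(x_1,\dots,x_{d-1}) \in (\mathbb{F}_\ell^\times)^{d-1}$ \emph{liftable} if $\Phi(x_1,\dots,x_{d-1},\cdot)$ has a simple root in $\mathbb{F}_\ell$. At most $d$ zeros lie above each vector, and $O(\ell^{d-2})$ vectors have a zero coordinate or a zero discriminant. So there are at least $\ell^{d-1}/2d$ liftable vectors.

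\subsection{The key variance upper bound}\label{S42}

We may assume that $\varepsilon$ is small in terms of $d$. Put
\[
X = A^{1/m}, \qquad T = X^k, \qquad T_3 = X^{k_3},
\]
and let $\Theta=X$ in the narrow case and $\Theta=1$ in the wide case. Inspecting the three classes of $d$ modulo $3$, we find that
\begin{equation}\label{sizes}
T^2T_3 = X^{d-1}, \qquad AT\Theta = X^d, \qquad T^2\Theta \leq A, \qquad (T\Theta)^2 \leq XTT_3.
\end{equation}
We write $Y \lessapprox Z$ if $Y \ll X^{C\varepsilon}Z$ for some $C$ depending only on $d$, and $Y \approx Z$ if $Y \lessapprox Z \lessapprox Y$.

A \emph{slice} is a tuple $(\ell,x_1,\dots,x_{d-1})$ of integers such that, with $x_0=t\ell$:
\begin{itemize}
\item $\ell \in [X^\varepsilon,2X^\varepsilon]$ is a prime that splits completely in $\mathbb{K}$;
\item $(x_1,\dots,x_{d-1})$ lies in $x_0X\mathcal{B}$, satisfies \eqref{cong} and is liftable modulo $\ell$;
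\item no prime $p>w$ divides both $y_1$ and $y_2$.
\end{itemize}
Note that $x_0$ satisfies \eqref{cong}. Moreover, $\gcd(y_1,y_2)$ and the signs of the $y_i$ are the same for all slices. Among the vectors in $x_0X\mathcal{B}$ satisfying \eqref{cong}, the last condition excludes a proportion $O_d(1/w)+o(1)$. So for each $\ell$ a proportion at least $1/3d$ of these vectors give slices.

We choose a random slice by picking $\ell$ uniformly and then $(x_1,\dots,x_{d-1})$ uniformly, and we write $\E$ for expectation. By the Chebotarev density theorem, each slice has probability
\begin{equation}\label{prob}
\ll X^{-\varepsilon-(1+\varepsilon)(d-1)}\log X.
\end{equation}

To a slice we attach the vector
\[
\bu = \frac{(M_1(\bx),M_2(\bx),M_3(\bx))}{g\ell^m} \in \Z^3.
\]
It is primitive, and $|u_1|,|u_2| \approx T$ and $|u_3| \approx T_3$. By the divisor bound, only $X^{o(1)}$ slices share given values of $\ell$ and $\bu$.

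Let $D = gW\ell^m/g'$. By Hensel's lemma there is $z \in [0,D)$ such that, for all $h \in \Z$, the value $x_d = z+Dh$ satisfies \eqref{cong} and $\ell^m \mid F(\bx)$. We fix such a $z$ for each slice and define
\[
P(h) = -\frac{f_{\ba_0}(\bx)}{gW\ell^m}.
\]
Then $P'(h) = -\partial_dF(\bx)/g'$ is an integer coprime to $W\ell$ for $h \in \Z$. The coefficients of $P$ of degree at least $2$ are multiples of $gW\ell^m/g'^2$. For large $N$ it follows that $P \in \Z[h]$ and that
\begin{equation}\label{perm}
\text{$P$ permutes the residues modulo every power of every prime $p \mid W\ell$.}
\end{equation}
The leading coefficient of $P$ is $\lambda_\ell = \lambda_*\ell^{m(d-1)}$, where $\lambda_*$ is a fixed integer composed of primes $p \leq w$. The point of the construction is that
\[
f_{\ba}(\bx)=0 \iff \bb \cdot \bu = P(h).
\]

Write $x_j = x_0X\xi_j$ for $1 \leq j \leq d$, and let $J$ be the interval of real $h$ for which $\xi_d \in I$. Its length is $\approx X$, and on $J$ we have
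\begin{equation}\label{deriv}
|P'| \asymp X^{(1+\varepsilon)(d-1)}, \qquad |P''| \lessapprox X^{d-2}.
\end{equation}
If $\bb \in \R^3$ and $\omega(\bb/A) \neq 0$, then
\[
f_{\ba}(\bx) = (x_0X)^d\bigl(F_\infty(\xi)+Y_{W\bb/A}(\xi)+O(1/X)\bigr).
\]
By Lemma~\ref{Lreal}, the equation $\bb \cdot \bu = P(h)$ thus has exactly one real solution in $J$, and it lies in the middle third.

Our counting function is
\[
\mathcal{N}(\bb) = \E\,\nu(\bb \cdot \bu), \qquad \text{where} \qquad \nu(s) = \sum_{\substack{h \in J \cap \Z\\ P(h)=s}} |P'(h)|.
\]

\begin{proposition}\label{Pvar}
We have $\langle (\mathcal{N}-1)^2 \rangle \leq O_d(w^{-1/2d})+o(1)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P1}]
If $\mathcal{N}(\bb)>0$ then $f_{\ba}$ has a zero with $0<|\bx| \ll A^{(1+\varepsilon)/m}$. The proportion of $\bb$ with $\mathcal{N}(\bb)=0$ is at most $\langle (\mathcal{N}-1)^2 \rangle$.
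\end{proof}

\subsection{A first moment estimate}\label{S43}

\begin{lemma}\label{Lfirst}
Uniformly over slices and integers $s$, we have $\langle \mathbf{1}_{\bb \cdot \bu=s} \rangle \lessapprox X^{-d}$ and $\langle \nu(\bb \cdot \bu) \rangle = 1+o(1)$.
\end{lemma}

\begin{proof}
The vectors $(u_2,-u_1,0)$ and $(u_3,0,-u_1)$ have norm $\lessapprox T\Theta \leq A/X$, and $\bu$ is primitive. So Lemma~\ref{LPoisson} gives $\langle \mathbf{1}_{\bb \cdot \bu=s} \rangle = \varphi(s)+O(X^{-2d})$. Here $\varphi$ has integral $1$, is supported in $P(J)$, and satisfies $\varphi \lessapprox X^{-d}$ and $|\varphi'| \lessapprox X^{-2d}$. By \eqref{deriv}, the function $|P'(h)|\varphi(P(h))$ has derivative $\lessapprox X^{-2}$ on $J$. Its sum over $J \cap \Z$ therefore differs by $o(1)$ from its integral, which is $1$.
\end{proof}

\subsection{Pairs of slices}

We now take two independent random slices and mark the data of the second with a tilde. Then
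\[
\langle \mathcal{N}^2 \rangle = \E\,\cC, \qquad \text{where} \qquad \cC = \langle \nu(\bb \cdot \bu)\tilde\nu(\bb \cdot \tilde\bu) \rangle.
\]
Put $\bc_i = (u_i,\tilde u_i)$, $\bh = (h,\tilde h)$ and $\bP(\bh) = (P(h),\tilde P(\tilde h))$. Thus $\cC$ is a weighted count of the integral solutions of
\begin{equation}\label{system}
b_1\bc_1+b_2\bc_2+b_3\bc_3 = \bP(\bh).
\end{equation}
Let $\bv = \bu \times \tilde\bu$. Up to sign its coordinates are the $\det(\bc_i,\bc_j)$, and $v_3=\det(\bc_1,\bc_2)$. We have $|\bv| \lessapprox T^2\Theta \leq A$. If $\bv \neq \mathbf{0}$ we put
\[
G = \gcd(\bv) = \#\{\gamma \in (\R/\Z)^2 : \gamma \cdot \bc_1 = \gamma \cdot \bc_2 = \gamma \cdot \bc_3 = 0\}.
\]
By \eqref{prob}, for any $Z \geq 0$ we have
\begin{equation}\label{columns}
\E\,Z(\bc_1,\bc_2,\bc_3) \lessapprox \frac{1}{T^4T_3^2} \sum Z(\bc_1,\bc_2,\bc_3),
\end{equation}
where the sum is over integer vectors with non-zero coordinates such that $|\bc_1|,|\bc_2| \approx T$ and $|\bc_3| \approx T_3$.

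Call $\bh \in J \times \tilde J$ \emph{admissible} if \eqref{system} has a real solution with $\omega(\bb/A) \neq 0$. Let $i=3$ in the narrow case and $i=1$ in the wide case, so that $|u_i| \approx T\Theta$, and put
\[
\phi(\bh) = \frac{P(h)}{u_i}-\frac{\tilde P(\tilde h)}{\tilde u_i}.
\]
Both partial derivatives of $\phi$ have absolute value $\approx A/X$. Taking the determinant of \eqref{system} with $\bc_i$, we see that admissible points satisfy
\begin{equation}\label{meet}
|\phi(\bh)| \lessapprox \frac{A|\bv|}{(T\Theta)^2} \lessapprox \frac{A}{\Theta}.
\end{equation}
Let $\cH$ be the set of integral $\bh \in J \times \tilde J$ with $|\phi(\bh)| \leq X^{C_0\varepsilon}A/\Theta$. We choose $C_0=C_0(d)$ so large that $|\phi|$ is at most half of this bound within distance $1$ of any admissible point. Clearly $\#\cH \lessapprox X^2/\Theta$.

\begin{lemma}\label{Ltrivial}
If $\bv \neq \mathbf{0}$ then $\cC \lessapprox G(1+TT_3/|\bv|)$.
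\end{lemma}

\begin{proof}
By \eqref{meet} there are $\lessapprox X(1+X|\bv|/(T\Theta)^2)$ admissible integral points. For each of them the solutions $\bb$ differ by multiples of $\bv/G$, so there are $\ll 1+AG/|\bv| \lessapprox AG/|\bv|$ relevant ones. Each solution has weight $\lessapprox X^{2d-2}/A^3$. The claim follows from \eqref{sizes}.
\end{proof}

In the narrow case $\cH$ is a thin neighbourhood of a curve. Its slope is given by
\[
\kappa(\bh) = \frac{P'(h)\tilde u_3}{\tilde P'(\tilde h)u_3},
\]
and $|\nabla\kappa| \lessapprox 1/X$. We call $\bh \in \cH$ \emph{bad} if $\|\eta\kappa(\bh)\| \leq X^{-1/4}$ for some integer $1 \leq \eta \leq X^{1/5}$, and \emph{good} otherwise. Let $\cH_{\mathrm{bad}}$ be the set of bad points. In the wide case we put $\cH_{\mathrm{bad}}=\emptyset$.

\begin{lemma}\label{Lbad}
In the narrow case the following statements hold.
\begin{enumerate}
\item[(i)] If $\bh$ is good, then $\Z^2$ has a basis of vectors $\be=(\eta,\tilde\eta)$ with $|\be| \ll X^{3/10}$ and $|\tilde\eta-\kappa(\bh)\eta| \ll X^{-1/5}$.
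\item[(ii)] We have $\E\,\#\cH_{\mathrm{bad}} \lessapprox X^{19/20}$. The pairs with $(\tilde x_1,\tilde x_2)=(x_1,x_2)$ contribute $\lessapprox X^{19/20-2}$ to this expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
The definitions give
\begin{align*}
\phi(\bh) &= -\frac{A}{W}\bigl(R(\xi)-R(\tilde\xi)+O(1/X)\bigr),\\
\kappa(\bh) &= (\ell/\tilde\ell)^{m-1}\,\partial_dR(\xi)/\partial_dR(\tilde\xi)+O(1/X).
\end{align*}
In particular $\kappa \asymp 1$. For (i), consider the norm $\max\{X^{-1/4}|\eta|,X^{1/4}|\tilde\eta-\kappa(\bh)\eta|\}$, whose unit ball has area $4$. Its first minimum on $\Z^2$ is at least $X^{-1/20}$, since $\bh$ is good. So its second minimum is $O(X^{1/20})$, as required.

For (ii), fix the first slice, $h$, $\tilde\ell$ and $\tilde x_1,\dots,\tilde x_{d-2}$. By Lemma~\ref{Lreal}(ii), distinct integer pairs $(\tilde x_{d-1},\tilde x_d)$ give points $(R(\tilde\xi),\partial_dR(\tilde\xi))$ at distance $\gg X^{-1-\varepsilon}$ from each other. If $\bh \in \cH$, the first coordinate lies in a fixed interval of length $\lessapprox 1/X$. If $\bh$ is bad, the second lies in a fixed union of intervals, each longer than $1/X$, of total length $O(X^{-1/20})$. This leaves $\lessapprox X^{19/20}$ pairs $(\tilde x_{d-1},\tilde x_d)$.

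There are $\lessapprox X^{d-1}$ choices of $h,\tilde\ell,\tilde x_1,\dots,\tilde x_{d-2}$, or $\lessapprox X^{d-3}$ if $\tilde x_1$ and $\tilde x_2$ are prescribed. We conclude by \eqref{prob}.
\end{proof}

\subsection{Degenerate pairs}

We first dispose of the pairs for which $v_3$ is small.

\begin{lemma}\label{Ldiag}
The pairs with $\bv=\mathbf{0}$ contribute $o(1)$ to $\E\,\cC$.
\end{lemma}

\begin{proof}
Here $\tilde\bu=\bu$. For a given first slice and a given $\tilde\ell$, there are $X^{o(1)}$ second slices. By \eqref{deriv} and Lemma~\ref{Lfirst} we have $\cC \ll \max\tilde\nu \ll X^{(1+\varepsilon)(d-1)}$. So by \eqref{prob} the pairs with $\tilde\ell=\ell$ contribute $\ll X^{-\varepsilon+o(1)}$.

If $\tilde\ell \neq \ell$, then $\lambda_\ell/\lambda_{\tilde\ell}$ is not a $d$-th power, because $d \nmid m(d-1)$. Hence the curve $P(h)=\tilde P(\tilde h)$ contains no line of rational slope. By the theorem of Bombieri and Pila it has $\lessapprox X^{1/2}$ integral points in $J \times \tilde J$. Lemma~\ref{Lfirst} now gives $\cC \lessapprox X^{1/2}X^{2d-2}X^{-d}$, and these pairs contribute $\lessapprox X^{-1/2}$.
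\end{proof}

\begin{lemma}\label{Lsmall}
For $0<\delta<1$, the pairs with $0<|v_3| \leq \delta^2T^2$ contribute $\lessapprox \delta$ to $\E\,\cC$.
\end{lemma}

\begin{proof}
Let $0<\beta<1$ and consider either of the events
\[
\{v_3 \neq 0, \ |\bv| \leq \beta TT_3\}, \qquad \{0<|v_3| \leq \beta^2T^2\}.
\]
We claim that its contribution to $\E\,G$ is $\lessapprox \beta^2$. Fix $\bc_3$ and an element $\gamma$ of order $q$ with $\gamma \cdot \bc_3=0$. We count the independent vectors $\bc_1,\bc_2 \in \Lambda_\gamma$, which exist only if $q \lessapprox T^2$.

In the first event both vectors lie in the convex set given by $|\bc| \lessapprox T$ and $|\det(\bc,\bc_3)| \leq \beta TT_3$, whose area is $\lessapprox \beta T^2$. In the second event both lie in a disc of area $\lessapprox T^2$. Once $\bc_1$ is chosen, both also lie in the part of this disc where $|\det(\bc,\bc_1)| \leq \beta^2T^2$, whose area is $\lessapprox \beta^2T^2$. In each event Lemma~\ref{Lplane}(i) leaves $\lessapprox \beta^2T^4/q^2$ choices. The claim follows from Lemma~\ref{Lplane}(ii), \eqref{gcdsum} and \eqref{columns}.

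We now apply Lemma~\ref{Ltrivial}. For the pairs with $|\bv| \leq \delta TT_3$ we use the first event with dyadic $\beta \leq \delta$, and obtain $\lessapprox \sum_\beta \beta^{-1}\beta^2 \ll \delta$. The other pairs have $\cC \lessapprox G/\delta$, and we use the second event with $\beta=\delta$.
\end{proof}

\begin{lemma}\label{Lzero}
The pairs with $v_3=0$ and $\bv \neq \mathbf{0}$ contribute $o(1)$ to $\E\,\cC$.
\end{lemma}

\begin{proof}[Proof for $d \neq 5$]
We have $y_1/y_2=\tilde y_1/\tilde y_2$, and hence $(y_1,y_2)=(\tilde y_1,\tilde y_2)$. This event has probability $\lessapprox T^{-2}$. The vector $\bv$ is proportional to $(y_2,-y_1,0)$, so $|\bv| \approx GT$. Also $|\bv| \lessapprox TT_3$. Lemma~\ref{Ltrivial} gives $\cC \lessapprox T_3$, so the contribution is $\lessapprox X^{k_3-2k}$. This suffices unless $(k,k_3)=(1,2)$, that is unless $d=5$.
\end{proof}

\subsection{Handling the case of quintic hypersurfaces}

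From now on we put
\[
L = X^{1/100d}.
\]

\begin{proof}[Proof of Lemma~\ref{Lzero} for $d=5$]
We are in the narrow case, with $T=X$, $T_3=X^2$ and $A=X^3$. The pairs in question have $(\tilde x_1,\tilde x_2)=(x_1,x_2)$, an event of probability $\lessapprox X^{-2}$. Call $\bh \in \cH$ a \emph{solution} if it contributes to $\cC$. By the proof of Lemma~\ref{Ltrivial}, each solution contributes $\lessapprox X$. As $\#\cH \lessapprox X$, any fixed power saving will do.

The vectors $\bc_1$ and $\bc_2$ are proportional to $\bc_0=(\ell,\tilde\ell)$. So by \eqref{system} every solution satisfies
\[
\Delta \mid \det(\bc_0,\bP(\bh)), \qquad \text{where } \Delta=\det(\bc_0,\bc_3).
\]
The pairs with $|\Delta| \leq X^{7/4}$ have probability $\lessapprox X^{-9/4}$ and may be ignored. By Lemma~\ref{Lbad}(ii), we may also ignore bad solutions.

Partition the plane into squares of side $X^{1/2}$, and consider a square containing a good solution. Take the basis that Lemma~\ref{Lbad}(i) attaches to it. For $\be$ in this basis and any $\bh \in \Z^2$, the coefficient of $j^5$ in the integer polynomial $\det(\bc_0,\bP(\bh+j\be))$ is
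\[
\ell\lambda_{\tilde\ell}\tilde\eta^5-\tilde\ell\lambda_\ell\eta^5.
\]
This has absolute value $\lessapprox X^{3/2}$. It vanishes for at most one real direction, so we can choose $\be$ for which it is non-zero. Suppose that $\Delta$ divides the polynomial at six integers in an interval of length $L$. By Lagrange interpolation, $\Delta$ then divides the product of the leading coefficient and a Vandermonde determinant of size at most $L^{15}$. This is impossible, since $|\Delta|>X^{7/4}$.

To each solution $\bh$ in the square attach the points $\bh+j\be$ with $0 \leq j<L$. They lie in $\cH$, because $|\partial_{\be}\phi| \lessapprox X^{-1/5}A/X$ near the square. By the previous paragraph, each point of $\cH$ arises at most five times from any one square, and it can only arise from $O(1)$ squares. So there are $\ll \#\cH/L$ good solutions, which gives the required saving.
\end{proof}

\subsection{Second moment estimates}

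Choose $C_1=C_1(d)$ so large that Lemma~\ref{Lsmall} gives $o(1)$ for $\delta=X^{-C_1\varepsilon}$. We call a pair \emph{generic} if $|v_3|>\delta^2T^2$, and in this section expectations are restricted to generic pairs. For these we have $|v_3| \approx T^2$ and $|\bv| \approx \Theta T^2$. In the narrow case the lower bound for $|\bv|$ follows from $\bu \cdot \bv=0$.

For $\bt \in \R^2$ and $s \in \R$, let $\bb(\bt,s)$ be the real solution of $\sum b_i\bc_i=\bt$ with $b_3=s$. Let
\[
\Gamma = \{\gamma \in (\R/\Z)^2 : \gamma \cdot \bc_1=\gamma \cdot \bc_2=0\},
\]
a group of order $|v_3|$. For $\gamma \in \Gamma$, let $\theta=\theta(\gamma) \in (-1/2,1/2]$ represent $\gamma \cdot \bc_3$. Detecting the integrality of $b_1$ and $b_2$ with characters, we obtain
\[
\cC = \sum_{\gamma \in \Gamma} \sum_{\bh \in \cH} \frac{|P'(h)\tilde P'(\tilde h)|}{A^3|v_3|}\, e(\gamma \cdot \bP(\bh)) \sum_{s \in \Z} \omega\Bigl(\frac{\bb(\bP(\bh),s)}{A}\Bigr)e(-s\theta).
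\]
Since $\partial\bb/\partial s=\bv/v_3$, the weight in the inner sum is supported on an interval of length $\lessapprox A/\Theta$ and is smooth at the scale $\approx A/\Theta \geq T^2$. By Poisson summation we may replace this sum by an integral. We may also restrict $\gamma$ to
\[
\Gamma^* = \{\gamma \in \Gamma : |\theta| \leq X^{C_2\varepsilon}T^{-2}\},
\]
for a suitable $C_2=C_2(d)$. Both steps cost less than any fixed power of $1/X$.

Put $s_0(h)=P(h)/u_3$ in the narrow case and $s_0=0$ in the wide case. Shifting $s$ by $s_0(h)$, we arrive at
\begin{equation}\label{expand}
\cC = \sum_{\gamma \in \Gamma^*} S_\gamma+O(1/X), \qquad S_\gamma = \sum_{\bh \in \Z^2} \Psi_\gamma(\bh)\,e\bigl(\gamma \cdot \bP(\bh)-\theta s_0(h)\bigr),
\end{equation}
where
\[
\Psi_\gamma(\bh) = \frac{|P'(h)\tilde P'(\tilde h)|}{A^3|v_3|} \int_{\R} \omega\Bigl(\frac{\bb(\bP(\bh),s+s_0(h))}{A}\Bigr)e(-s\theta)\,\mathrm{d}s
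\]
on $J \times \tilde J$, and $\Psi_\gamma=0$ elsewhere. This function is smooth and vanishes at inadmissible points.

Fix a smooth partition of unity on $\R^2$ by functions $\chi \geq 0$ with $|\nabla\chi| \ll X^{-1/2}$, whose supports have diameter $O(X^{1/2})$ and bounded overlap.

\begin{lemma}\label{Lweight}
We have $|\Psi_\gamma| \lessapprox \Theta X^{-2}$. For $\be=(\eta,\tilde\eta)$ we have
\[
|\partial_{\be}(\chi\Psi_\gamma)| \lessapprox \Theta X^{-2}\bigl(|\be|X^{-1/2}+|\tilde\eta-\kappa\eta|\bigr).
\]
Here $\kappa$ is evaluated at any point of $J \times \tilde J$ within distance $1$ of the support of $\chi$. In the wide case the last term is omitted.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{sizes} and \eqref{deriv}. In the wide case we have $|\partial_{\be}\bb| \lessapprox X^{d-1}|\be|/T=A|\be|/X$. In the narrow case $b_3=s+s_0(h)$ has derivative $\lessapprox A|\be|/X$, while
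\[
b_1\bc_1+b_2\bc_2 = \bigl(0,\tilde P(\tilde h)-P(h)\tilde u_3/u_3\bigr)-s\bc_3.
\]
The derivative of the right-hand side is $(0,\tilde P'(\tilde h)(\tilde\eta-\kappa(\bh)\eta))$. So $b_1$ and $b_2$ have derivatives $\lessapprox A|\tilde\eta-\kappa(\bh)\eta|$. We finish by differentiating under the integral sign, using \eqref{deriv} and the fact that $\kappa$ varies by $\lessapprox X^{-1/2}$ near the support of $\chi$.
\end{proof}

We split \eqref{expand} according to whether the order of $\gamma$ exceeds $Q=L^3$.

\begin{lemma}\label{Lmajor}
The terms of \eqref{expand} in which $\gamma$ has order at most $Q$ contribute at most $1+O_d(w^{-1/2d})+o(1)$ to $\E\,\cC$.
\end{lemma}

\begin{proof}
Let $\gamma \in \Gamma^*$ have order $q \leq Q$. Then $\theta \in q^{-1}\Z$, which forces $\theta=0$. Thus $q \mid \bv$ and $\Psi_\gamma=\Psi_0$. A change of variables shows that $\int\Psi_0=\int\omega=1$. Put
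\[
\mathfrak{s}(\gamma) = \frac{1}{q^2}\sum_{\bh \bmod q} e(\gamma \cdot \bP(\bh)).
\]

We compare the sum of $\chi\Psi_0$ over each class modulo $q$ with $q^{-2}\int\chi\Psi_0$. In the wide case let $\be_1,\be_2$ be the standard basis. In the narrow case, if a good point lies within distance $1$ of the support of $\chi$, let $\be_1,\be_2$ be the basis from Lemma~\ref{Lbad}(i). By Lemma~\ref{Lweight}, the function $\chi\Psi_0$ varies by $\lessapprox qX^{-1/5}\Theta X^{-2}$ on any parallelogram with sides $q\be_1$ and $q\be_2$. For the remaining $\chi$, we bound both the sum and the integral trivially in terms of the number of nearby bad points. Summing over $\chi$ and over the classes, and recalling that $\#\cH \lessapprox X^2/\Theta$, we get
\[
|S_\gamma-\mathfrak{s}(\gamma)| \lessapprox QX^{-1/5}+\#\cH_{\mathrm{bad}}/X.
\]
At most $Q^3$ elements have order at most $Q$. By Lemma~\ref{Lbad}(ii) the total error has expectation $\lessapprox Q^4X^{-1/20} \leq X^{-1/100}$.

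The term $\gamma=0$ contributes at most $1$. Let $q>1$. Since $\bu$ and $\tilde\bu$ are primitive and $\gamma_1\bu+\gamma_2\tilde\bu=0$, each coordinate of $\gamma$ has order $q$ and determines the other. So at most $q$ elements of $\Gamma^*$ have order $q$. By \eqref{perm} we have $\mathfrak{s}(\gamma)=0$ unless $q$ is coprime to $W\ell\tilde\ell$. In that case $q>w$, and $\mathfrak{s}(\gamma) \ll_d q^{-1/d}$ by \eqref{Hua}.

It remains to bound the probability that $q \mid \bv$ for such $q$. Condition on the first slice and on $\tilde\ell$. For large $A$, each class of $(\tilde x_1,\dots,\tilde x_{d-1})$ modulo $q$ has probability at most $4dq^{1-d}$. A product of $j \geq 1$ independent uniform residues takes no value more often than $0$, and it vanishes with probability at most $\tau(q)^{j}/q$. Now $q \mid \bv$ means that $\tilde\bu \equiv \mu\bu \bmod q$ for a unit $\mu$. For $d \geq 4$ there are at most $q$ values of $\mu$, and each prescribes three such products. For $d=3$ the third coordinate determines $\mu$, and two residues are then prescribed. In both cases the probability is $\ll_d q^{-2+1/2d}$. The terms with $q>1$ therefore contribute
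\[
\ll_d \sum_{q>w} q \cdot q^{-1/d} \cdot q^{-2+1/2d} \ll_d w^{-1/2d}. \qedhere
\]
\end{proof}

\begin{lemma}\label{Lminor}
The terms of \eqref{expand} in which $\gamma$ has order greater than $Q$ contribute $o(1)$ to $\E\,\cC$.
\end{lemma}

\begin{proof}
Fix $\bc_3$. If $\gamma \in \Gamma^*$ has order $q$, then $q \lessapprox T^2$, so $\gamma \cdot \bc_3$ takes $\lessapprox 1$ values. For each $\gamma$ there are $\lessapprox T^4/q^2$ choices of independent $\bc_1,\bc_2 \in \Lambda_\gamma$. So Lemma~\ref{Lplane}(ii), \eqref{gcdsum} and \eqref{columns} give
\begin{equation}\label{Gammastar}
\E\,\#\Gamma^* \lessapprox 1.
\end{equation}
We also have $|S_\gamma| \lessapprox 1$ by Lemma~\ref{Lweight}. Again any fixed power saving will do.

For each $\chi$ with $\chi\Psi_\gamma \neq 0$ we choose a vector $\be=(\eta,\tilde\eta)$. In the wide case we take $\be=(1,0)$. In the narrow case, Dirichlet's theorem provides a primitive $\be$ with $|\be| \ll L$ and $|\tilde\eta-\kappa\eta| \leq 1/L$. Let $K=\lfloor L^{9/10} \rfloor$. In the part of $S_\gamma$ weighted by $\chi$, replace $\bh$ by $\bh+j\be$ and average over $1 \leq j \leq K$. By Lemma~\ref{Lweight}, we can remove the shift from $\chi\Psi_\gamma$ with an error $\lessapprox L^{-1/10}$, after summing over $\chi$.

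The sum over $j$ is now an exponential sum with a polynomial phase, in which the coefficient of $j^d$ is
\[
\gamma \cdot (\lambda_\ell\eta^d,\lambda_{\tilde\ell}\tilde\eta^d)+O(1/X).
\]
The error term comes from $\theta s_0$. Let $\mathcal{R}$ be the set of all vectors
\[
\bc_4 = s(\lambda_\ell\eta^d,\lambda_{\tilde\ell}\tilde\eta^d), \qquad s \in \Z, \quad 1 \leq s \leq L^{1/10},
\]
as $\ell$, $\tilde\ell$ and $\be$ run over their possible values. Then $\#\mathcal{R} \lessapprox L^{21/10}$ and $\gcd(\bc_4) \lessapprox L^{1/10}$. Call $\gamma$ \emph{resonant} if $\|\gamma \cdot \bc_4\| \leq L^{-5/2}$ for some $\bc_4 \in \mathcal{R}$. Since $K^{1/10-d} \ll L^{-13/5}$, Lemma~\ref{LWeyl} applies when $\gamma$ is not resonant. It gives $|S_\gamma| \lessapprox L^{-1/10}+K^{-c_d}$, which is enough by \eqref{Gammastar}.

We finally count the resonant $\gamma$ of order $q>Q$. Fix $\bc_4$ and $\bc_3$, and suppose first that $\Delta=\det(\bc_3,\bc_4) \neq 0$. There are $\lessapprox 1+qL^{-5/2}$ possible values of $(\gamma \cdot \bc_3,\gamma \cdot \bc_4)$. By Lemma~\ref{Lplane}(iii) and \eqref{gcdsum}, the number of triples $(\gamma,\bc_1,\bc_2)$ is
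\[
\lessapprox L^{1/10}\sum_{Q<q \lessapprox T^2} \gcd(q,\Delta)\bigl(1+qL^{-5/2}\bigr)\frac{T^4}{q^2} \lessapprox T^4L^{-12/5}.
\]
Summing over $\bc_3$ and $\bc_4$ and using \eqref{columns}, we get a contribution $\lessapprox L^{-3/10}$.

In the wide case $\Delta$ cannot vanish, because $\tilde u_3 \neq 0$. In the narrow case it vanishes for $\lessapprox T_3$ vectors $\bc_3$, for each $\bc_4$. By the proof of \eqref{Gammastar}, these contribute $\lessapprox L^{21/10}/T_3 \leq 1/X$.
\end{proof}

\subsection{Proof of the key variance upper bound}

\begin{proof}[Proof of Proposition~\ref{Pvar}]
By Lemmas~\ref{Ldiag}, \ref{Lsmall} and \ref{Lzero}, the pairs that are not generic contribute $o(1)$ to $\langle \mathcal{N}^2 \rangle$. So \eqref{expand} and Lemmas~\ref{Lmajor} and \ref{Lminor} give
\[
\langle \mathcal{N}^2 \rangle \leq 1+O_d(w^{-1/2d})+o(1).
\]
We have $\langle 1 \rangle=1+o(1)$, and $\langle \mathcal{N} \rangle=1+o(1)$ by Lemma~\ref{Lfirst}. Expanding the square completes the proof.
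\end{proof}

\section{In a linear system the counting function is rarely zero}\label{S5}

We now prove Proposition~\ref{P2}. This section is independent of Section~\ref{S4}, and some letters are reused. We put $X=A^{9/8}$, and for $\bx \in \Z^{n+1}$ we write $\by=(x_0,\dots,x_3)$ and $\xi=\bx/X$.

\subsection{The counting function}

For $v=\infty$ and $v=p \leq w$, choose a zero $\zeta_v$ of $f_{\alpha_v}$ at which $x_0 \cdots x_n\,\partial_0f_{\alpha_v}$ does not vanish, with $\zeta_p \in \Z_p^{n+1}$. Let $\mathcal{B} \subset (\R^\times)^{n+1}$ be a small compact box about $\zeta_\infty$, such that $\partial_0f_{\alpha_\infty} \neq 0$ on $\mathcal{B}$ and $f_{\alpha_\infty}$ has opposite signs on the two faces where $\xi_0$ is constant.

Let $\rho(\beta)$ be the density at $0$ of $f_\beta(\xi)$, for $\xi$ uniform in $\mathcal{B}$. It is homogeneous of degree $-1$, and it is continuous and positive near $\alpha_\infty$. So for small $U$ we have
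\begin{equation}\label{flat}
\int\omega\rho^2 \leq \Bigl(1+\frac1w\Bigr)\Bigl(\int\omega\rho\Bigr)^2.
\end{equation}

Let $\bx$ be chosen uniformly among the integer vectors in $X\mathcal{B}$ such that:
\begin{enumerate}
\item[(a)] for $p \leq w$ we have $x_0 \in \zeta_{p,0}+W(\partial_0f_{\alpha_p}(\zeta_p))^{-1}\Z_p$, and $x_j \in \zeta_{p,j}+W\Z_p$ for $j \geq 1$;
\item[(b)] no prime $p>w$ divides both $x_0$ and $x_1$;
\item[(c)] no non-zero $\bc \in \Z^4$ with $|\bc| \leq X^{3/10}$ is orthogonal to $\by$.
\end{enumerate}
For large $N$, the value of $\gcd(x_0,x_1)$ is then fixed and $W \mid f_{\ba}(\bx)$. Moreover, for $p \leq w$, Hensel's lemma shows that $f_{\ba}(\bx)/W$ is uniform in $\Z_p$ when $x_0$ is uniform in the $p$-adic class in (a).

A primitive $\bc$ as in (c) is orthogonal to $O(X^3/|\bc|)$ vectors $\by$, so (c) excludes a proportion $O(X^{-1/10})$. In (b), the primes beyond $w'$ exclude a proportion $O(1/w')+o(1)$. Hence $(\xi,\bx)$ equidistributes in $\mathcal{B} \times \prod_p\Z_p^{n+1}$. The limit is the product of the normalised Haar measures on $\mathcal{B}$ and on the sets given by (a) and (b). We define
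\[
\mathcal{N}(\bb) = AX^d\,\E\,\mathbf{1}_{f_{\ba}(\bx)=0}.
\]

The next lemma adapts \cite[Lemma~2.1]{BZ} to the set $\mathscr{M}_1$.

\begin{lemma}\label{Lproduct}
Consider one vector $\bx$ as above, or two such vectors $\bx,\tilde\bx$ with $\by$ and $\tilde\by$ independent. The forms in the span of $\mathscr{M}_1$ that vanish at these vectors are spanned by integral forms of norm $O(A^{9/10})$.
\end{lemma}

\begin{proof}
By (c) and Minkowski's second theorem, the linear forms vanishing at $\by$ are spanned by integral forms $l$ of norm $O(X^{2/5})$. Let $\mathscr{I}$ be the space of quadratic forms in $x_0,\dots,x_3$ that vanish at the given vectors. It is spanned by the products $lx_i$ in the first case and by the products $l\tilde l$ in the second, as one sees by moving the vectors to coordinate points. These products have norm $O(X^{4/5})=O(A^{9/10})$.

The span of $\mathscr{M}_1$ is generated by the products $BH$, where $B$ is a monomial of degree $d-2$ in $x_0,x_1$ and $H$ is quadratic. Since $x_0$ is non-zero at the given vectors, each $H$ is congruent modulo $\mathscr{I}$ to some $x_0l'$ with $l'$ linear. Modulo $\sum_B B\mathscr{I}$ we can thus replace $x_1B'H$ by $x_0B' \cdot x_1l'$. Repeating this reduces any form to one of the shape $x_0^{d-2}H$. This vanishes at the given vectors only if $H \in \mathscr{I}$, so the space in the statement is $\sum_B B\mathscr{I}$.
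\end{proof}

\subsection{Moment estimates}

Write $\bb=(\bb',\bb'')$, where $\bb'$ consists of the coordinates attached to $\mathscr{M}_1$. By Lemma~\ref{Lproduct}, we can apply Lemma~\ref{LPoisson} to the sum over $\bb'$, uniformly in $\bb''$.

\begin{lemma}\label{Lmom}
We have $\langle \mathcal{N} \rangle=\int\omega\rho+o(1)$. The pairs $\bx,\tilde\bx$ with $\by$ and $\tilde\by$ independent contribute $(1+O_d(1/w))\int\omega\rho^2+o(1)$ to $\langle \mathcal{N}^2 \rangle$.
\end{lemma}

\begin{proof}
We begin with the second statement, and fix $\bb''$. By Lemma~\ref{LPoisson}, the normalised sum over $\bb'$ is
\[
\varphi(\xi,\tilde\xi)\sum_{q \geq 1}\mathfrak{s}_q(\bx,\tilde\bx)+O(1/A).
\]
Here $\varphi$ is the density at the origin of $(f_\beta(\xi),f_\beta(\tilde\xi))$ with respect to $\omega(\beta',\bb''/A)\,\mathrm{d}\beta'$, where $\beta=(\beta',\bb''/A)+\ba_0/WA$. The term $\mathfrak{s}_q$ collects the elements of order $q$ of the annihilator $\Gamma$. It equals the average over $\bb'$ modulo $q$ of
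\begin{equation}\label{sq}
\sum_{\substack{\gamma \in (\R/\Z)^2\\ \gamma \text{ of order } q}} e\Bigl(\gamma_1\frac{f_{\ba}(\bx)}{W}+\gamma_2\frac{f_{\ba}(\tilde\bx)}{W}\Bigr).
\end{equation}

We first find a bound that is uniform in $q$. The values of $\mathscr{M}_1$ at $\tilde\bx$ have bounded greatest common divisor, so $\mathfrak{s}_q \ll q$. Consider the matrix of values of $\mathscr{M}_1$ at $\bx$ and $\tilde\bx$. Its minors include the coordinates of $(x_i\tilde x_i)^{d-1}\,\by \wedge \tilde\by$ for $i \in \{0,1\}$. This gives $\varphi \ll X^2/|\by \wedge \tilde\by|$.

If $\mathfrak{s}_q \neq 0$ then $q$ divides all the minors. For $p>w$ dividing $q$, the two rows are non-zero and proportional modulo $p$, so by (b) we have $p \nmid x_i\tilde x_i$ for some $i \in \{0,1\}$. For $p \leq w$ the valuation of $x_0\tilde x_0$ is fixed. Hence $\by \wedge \tilde\by$ is divisible by a divisor $q' \gg q$ of $q$ that does not depend on the pair.

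Suppose in addition that $0<|\by \wedge \tilde\by| \leq \delta X^2$, where $\delta \ll 1$. The four vectors $(x_j,\tilde x_j)$ with $j \leq 3$ span $\R^2$. They lie in one of the $O(q^{3/2})$ lattices of index $q'$, and in one of $O(1/\delta)$ symmetric rectangles of area $O(\delta X^2)$. By Lemma~\ref{Lplane}(i), this has probability $O(\delta^3q^{-5/2})$. Summing dyadically, we obtain
\begin{equation}\label{dominate}
\E\,|\varphi\,\mathfrak{s}_q|\,\mathbf{1}_{0<|\by \wedge \tilde\by| \leq \delta X^2} \ll \delta^2q^{-3/2}.
\end{equation}

For fixed $\delta$, the functions $\varphi$ are equicontinuous on the region $|\by \wedge \tilde\by| \geq \delta X^2$. The term $\mathfrak{s}_q$ depends only on $\bx$, $\tilde\bx$ and $\bb''$ modulo $qW$. So by \eqref{dominate} and equidistribution, the expectation of the normalised sum is $\bar\varphi\sum_q\bar{\mathfrak{s}}_q+o(1)$, uniformly in $\bb''$. The bars denote means with respect to the limit measure.

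We have $\bar{\mathfrak{s}}_1=1$. If $q$ has a prime factor $p \leq w$, then every term of \eqref{sq} has mean zero, because $f_{\ba}(\bx)/W$ is uniform in $\Z_p$. Otherwise $|\mathfrak{s}_q| \leq q$, and $\mathfrak{s}_q=0$ unless $\tilde\by$ is a unit multiple of $\by$ modulo $q$. Hence $\bar{\mathfrak{s}}_q \ll_d q^{-2}$, and $\sum_q\bar{\mathfrak{s}}_q=1+O_d(1/w)$. Finally, the normalised sum of $\bar\varphi$ over $\bb''$ is a Riemann sum, and by the coarea formula it tends to $\int\omega\rho^2$.

For the first statement we argue in the same way with a single vector $\bx$. The density $\varphi$ is now bounded. The group $\Gamma$ has bounded order, which is composed of primes $p \leq w$. Thus only $\gamma=0$ survives in the limit.
\end{proof}

It remains to treat the pairs that $\mathscr{M}_1$ does not separate. This is the purpose of the other monomials in $\mathscr{M}$.

\begin{lemma}\label{Lhash}
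The pairs with $\by$ and $\tilde\by$ dependent contribute $o(1)$ to $\langle \mathcal{N}^2 \rangle$.
\end{lemma}

\begin{proof}
Such pairs have $\tilde\by=\by$, an event of probability $O(X^{-4})$. The equation $f_{\ba}(\bx)=f_{\ba}(\tilde\bx)$ then does not involve $\bb'$. Let $\Pi$ be the proportion of $\bb'' \ll A$ that satisfy it. By Lemma~\ref{LPoisson}, a proportion $O(1/AX^d)$ of the $\bb'$ satisfy $f_{\ba}(\bx)=0$. So each pair contributes $O(AX^d\Pi)$.

For $4 \leq j \leq d$, let $b_j$ and $b_j^*$ be the coordinates attached to the two monomials of $\mathscr{M}$ containing $x_j$, and fix all other coordinates. Write $x_0/x_1=z_0/z_1$ in lowest terms. The equation prescribes the value of
\[
\sum_{j=4}^d z_0^{d-j}z_1^{j-4}(x_j-\tilde x_j)(b_jx_0+b_j^*x_2).
\]
Once the coordinates of index less than $j$ are chosen, $b_jx_0+b_j^*x_2$ lies in at most $\gcd(z_1,x_j-\tilde x_j)$ classes modulo $z_1$. The lattice of $(b,b^*)$ with $z_1 \mid bx_0+b^*x_2$ has determinant $\asymp X$. By (c) its first minimum is $\gg X^{3/10}$, so its second is $\ll X^{7/10} \leq A$. Each class therefore accounts for $O(A^2/X)$ choices of $(b_j,b_j^*)$, and
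\[
\Pi \ll \prod_{j=4}^d \frac{\gcd(z_1,x_j-\tilde x_j)}{X}.
\]
The mean of this product over $\tilde x_4,\dots,\tilde x_d$ is $\ll X^{3-d+o(1)}$. The total contribution is $\ll AX^{-1+o(1)}=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
By the Cauchy--Schwarz inequality, Lemmas~\ref{Lmom} and \ref{Lhash}, and \eqref{flat}, we have
\[
\langle \mathbf{1}_{\mathcal{N}>0} \rangle \geq \frac{\langle \mathcal{N} \rangle^2}{\langle \mathcal{N}^2 \rangle} \geq 1-O_d(1/w)-o(1).
\]
Since $f_{\ba}$ has a non-trivial integral zero whenever $\mathcal{N}(\bb)>0$, this completes the proof.
\end{proof}

\end{document}
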